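\documentclass[11pt, a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cR{\mathcal{R}}
\def\cZ{\mathcal{Z}}
\def\d{\mathrm{d}}

\title{The reliability function of the Poisson channel\\ with dark current and feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the transmission of a message through a counting process whose intensity is controlled, within an interval $[\lambda_0,\lambda_1]$, by a sender who observes the counts. The best error exponent was found by Wyner without feedback, and by Lapidoth with feedback when the dark current $\lambda_0$ is zero. We determine it with feedback for every $\lambda_0>0$, at every rate and for every fixed number of messages. Girsanov's theorem turns the question into the control of a vector of likelihoods, which we solve by constructing matching supermartingales and submartingales. The same formulas hold for all asymmetric binary channels with positive transition probabilities.
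\end{abstract}

\section{Introduction}

Consider an optical link with direct detection. A message $\Lambda$ is drawn uniformly from $\{1,\dots,M\}$. When $\Lambda=i$, the receiver observes a counting process $(N_t)_{t\le T}$ with intensity
\[ \gamma^i_t\in[\lambda_0,\lambda_1]. \]
Here $\lambda_0$ is the dark current of the detector and $\lambda_1-\lambda_0$ is the peak power of the source. The sender sees the counts through a noiseless feedback link, so $\gamma^i_t$ may depend on the past of $N$. At time $T$ the receiver guesses $\Lambda$. We answer the following question:
\begin{center}
\emph{With $M\approx e^{RT}$ messages, at what exponential rate can the error probability decay?}
\end{center}
As a function of $R$, this exponent is called the reliability function.

\medbreak

Feedback does not increase the capacity of this channel \cite{Kabanov}. Without feedback, Wyner \cite{Wyner} proved that the reliability function is $\max_{0\le\rho\le1}[E_0(\rho)-\rho R]$, where $E_0$ is the Poisson version of Gallager's function \cite{Gallager}. Lapidoth \cite{Lapidoth} solved the problem with feedback for $\lambda_0=0$. In that case a single count rules out every message that was not emitting. With dark current no message is ever ruled out, and to our knowledge the problem has remained open.

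In discrete time, the reliability function with feedback is also a long-standing problem; see the account in \cite{NZ}. It is at most the sphere-packing exponent $\sup_{\rho\ge0}[E_0(\rho)-\rho R]$, by the work of Augustin \cite{Augustin} and Nakibo\u{g}lu \cite{Nakiboglu}. Berlekamp \cite{Berlekamp} studied the zero-rate exponent, and showed that on the binary symmetric channel it equals the exponent for three messages. Zigangirov \cite{Zigangirov} and D'yachkov \cite{Dyachkov} obtained achievable exponents by splitting the messages according to a tilted posterior, in the spirit of Horstein \cite{Horstein}. Burnashev \cite{Burnashev} improved Zigangirov's bound at low positive rates.

\medbreak

Our starting point is the approach of Baradel and Cormier \cite{BC}, who control the intensity of a spiking neuron in order to estimate an unknown parameter. They use Girsanov's theorem to write every control as a functional of one standard Poisson process, so that the parameter enters only through a likelihood. A feedback code is a control of this kind, with the message as the parameter. Under the reference measure, the $M$ likelihoods are driven by the same noise, and each of them can be steered separately. We show that the reliability function is
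\[ \max_{0\le\rho\le\rho_*}\,[E_0(\rho)-\rho R],\qquad\text{where}\quad E_0(\rho_*)=\max_{k\ge2}\,\min\Big\{J\Big(\frac1k\Big),\,J\Big(\frac2{k+1}\Big)\Big\} \]
and $J(s)=s\lambda_0+(1-s)\lambda_1-\lambda_0^s\lambda_1^{1-s}$. Thus feedback extends the range of $\rho$ in Wyner's formula from $[0,1]$ to $[0,\rho_*]$. Unlike \cite{Wyner,Lapidoth}, we do not consider an additional constraint on the average power.

There are two difficulties. First, the posterior cannot be split in a prescribed proportion once a few messages carry most of its mass. We construct a potential that behaves like a sum in the unlikely messages and like a product in the likely ones, and in which the weight of the leader is capped. Second, the channel is asymmetric. The hardest configuration then consists of $k_*$ tied messages, where $k_*\to\infty$ as $\lambda_0/\lambda_1\to0$, and the converse must handle a sender who adapts the proportion of emitting messages to the output.

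\medbreak

The paper is organized as follows. In Section~\ref{sec:problem}, we define the control problem and its analogue for discrete channels with two inputs, and we state the main result, Theorem~\ref{thm:main}. In Section~\ref{sec:upper}, we construct the controls. In Section~\ref{sec:lower}, we prove the converse, first for finitely many messages by a stopping argument, then at positive rates by a dynamic programming inequality. Section~\ref{sec:examples} contains two examples.

\section{The control problem}
\label{sec:problem}

\subsection{The two models}

We treat two models together. The second one is needed to construct controls for the first.

\medbreak
\noindent\textbf{Model (P).} Let $0<\lambda_0<\lambda_1$. We work on the canonical space of counting paths, with canonical process $N$, jump times $(\tau_n)$ and natural filtration $(\cF_t)$. A control is a family $\gamma=(\gamma^i)_{i\le M}$ of predictable processes with values in $[\lambda_0,\lambda_1]$. Given $\Lambda=i$, the process $N$ has intensity $\gamma^i$. We set $B:=\log(\lambda_1/\lambda_0)$.

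\medbreak
\noindent\textbf{Model (D).} Let $W_0\ne W_1$ be probability vectors on a finite set $\cZ$, with positive entries. Times are integers, and $(\cF_t)$ is generated by the outputs $Z_1,Z_2,\dots$. A control is a family of $\cF_{t-1}$-measurable inputs $\gamma^i_t\in\{0,1\}$. Given $\Lambda=i$ and $\cF_{t-1}$, the output $Z_t$ has law $W_{\gamma^i_t}$. We set $B:=\max_z|\log(W_1(z)/W_0(z))|$.

\medbreak
In both models $\Lambda$ is uniform on $\{1,\dots,M\}$, and the value function is
\[ v(T,M):=\inf\,\P(\hat\Lambda\ne\Lambda), \]
where the infimum is over all controls and all $\cF_T$-measurable estimators $\hat\Lambda$.

\subsection{Change of measure and the Bayes risk}

In Model (P), let $\Q$ be the law of a Poisson process with intensity $1$, and define
\[ L^i_t:=\prod_{\tau_n\le t}\gamma^i_{\tau_n}\,\exp\Big(\int_0^t(1-\gamma^i_u)\,\d u\Big). \]
We use Girsanov's theorem in the following form \cite[Ch.~VI]{Bremaud}: for a positive, bounded and predictable $\gamma^i$, the process $L^i$ is a $\Q$-martingale, and $L^i_T\,\d\Q$ is the law on $\cF_T$ of the counting process with intensity $\gamma^i$.

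In Model (D), let $\Q$ make the outputs independent and uniform. With $w_x:=|\cZ|\,W_x$, the likelihood of message $i$ is $L^i_t:=\prod_{u\le t}w_{\gamma^i_u}(Z_u)$.

In both cases, the posterior distribution of $\Lambda$ is proportional to $L_t=(L^i_t)_{i\le M}$. We write $L^{(1)}_t\ge L^{(2)}_t\ge\cdots$ for the ordered likelihoods. For $x\in\R_+^M$, let
\[ \cR(x):=\sum_i x_i-\max_i x_i=\min_j\sum_{i\ne j}x_i. \]
This function is positively homogeneous and non-decreasing in each coordinate.

\begin{lemma}
\label{lem:value}
We have $M\,v(T,M)=\inf_\gamma\E_\Q\,\cR(L_T)$. Moreover, $v(T,M)\ge\frac12v(T,k)$ for all $M\ge k$.
\end{lemma}
\begin{proof}
We have $\P(\hat\Lambda=\Lambda)=M^{-1}\E_\Q L_T^{\hat\Lambda}$, which is largest when $\hat\Lambda$ maximizes the likelihood. Since $\E_\Q\sum_iL^i_T=M$, the first claim follows. Next, choose $\lfloor M/k\rfloor$ disjoint groups of $k$ messages. The value of $\cR$ on the whole vector is at least the sum of its values on the groups. Hence $Mv(T,M)\ge k\lfloor M/k\rfloor v(T,k)\ge\frac M2v(T,k)$.
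\end{proof}

\subsection{The reliability function}

For a probability vector $a$ and a positive vector $x$, we denote the power means by
\[ m^a_\alpha(x):=\Big(\sum_ia_ix_i^\alpha\Big)^{1/\alpha}\quad(\alpha\ne0),\qquad m^a_0(x):=\prod_ix_i^{a_i}. \]
They are jointly continuous in $(\alpha,a,x)$, non-decreasing in $\alpha$, and concave in $x$ for $\alpha\le1$. For $\alpha,s\in[0,1]$, define
\[ \Gamma_\alpha(s):=\begin{cases}
s\lambda_0+(1-s)\lambda_1-m_\alpha^{(s,1-s)}(\lambda_0,\lambda_1)&\text{in Model (P)},\\[3pt]
-\log\sum_z m_\alpha^{(s,1-s)}\big(W_0(z),W_1(z)\big)&\text{in Model (D)}.
\end{cases} \]
The variable $s$ is the weight given to input $0$. The Chernoff and Gallager functions are
\[ J(s):=\Gamma_0(s),\qquad E_0(\rho):=\max_{s\in[0,1]}\Gamma_{1/(1+\rho)}(s),\quad\rho\ge0. \]
The function $J$ is smooth and strictly concave, with $J(0)=J(1)=0$. We denote its maximizer by $s_*$. For $s\in(0,1)$, the map $\alpha\mapsto\Gamma_\alpha(s)$ is strictly decreasing and vanishes at $\alpha=1$. Therefore $E_0$ is continuous and increases strictly from $E_0(0)=0$ to the limit $J(s_*)$. Let
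\begin{equation}
\label{eq:Estar}
E_*:=\max_{k\ge2}\,\min\Big\{J\Big(\frac1k\Big),\,J\Big(\frac2{k+1}\Big)\Big\},
\end{equation}
where $k$ is an integer. The maximum exists because the terms are positive and tend to zero. Since $1/k\ne2/(k+1)$, we have $0<E_*<J(s_*)$. We can thus define $\rho_*$, $s_-$, $s_+$ and $k_*$ by
\[ E_0(\rho_*)=E_*,\qquad\{s:J(s)>E_*\}=(s_-,s_+),\qquad k_*:=\lceil1/s_-\rceil. \]

\begin{assumption}
\label{ass:skew}
For all $s\in[0,\frac12]$, we have $J(s)\ge J(1-s)$.
\end{assumption}

By Lemma~\ref{lem:skew} below, this is no restriction for the Poisson channel or for channels with two outputs. Our main result is the following.

\begin{theorem}
\label{thm:main}
Consider Model (P), or Model (D) under Assumption~\ref{ass:skew}.
\begin{enumerate}
\item Let $R\ge0$, and let $M_T\ge k_*$ be integers such that $T^{-1}\log M_T\to R$. Then
\[ \lim_{T\to\infty}-\frac1T\log v(T,M_T)=F(R):=\max_{0\le\rho\le\rho_*}\,[E_0(\rho)-\rho R]. \]
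\item For every fixed $M\ge2$,
\[ \lim_{T\to\infty}-\frac1T\log v(T,M)=\begin{cases}J\big(\min\{s_*,1/M\}\big)&\text{if }M<k_*,\\ E_*&\text{if }M\ge k_*.\end{cases} \]
\end{enumerate}
\end{theorem}

\begin{remark}
The function $F$ equals the sphere-packing exponent at every rate where the supremum defining the latter is attained in $[0,\rho_*]$. At rate zero it is strictly smaller, since $F(0)=E_*<J(s_*)$. When $J(s)=J(1-s)$, formula \eqref{eq:Estar} gives $E_*=J(1/3)$ and $k_*=3$, in agreement with \cite{Berlekamp}.
\end{remark}

\subsection*{Some properties of the exponents}

\begin{lemma}
\label{lem:skew}
Assumption~\ref{ass:skew} holds in Model (P). It holds in Model (D) when $|\cZ|=2$, after exchanging the two inputs if necessary.
\end{lemma}
\begin{proof}
Write $s=\frac12-x$ with $x\in[0,\frac12]$. In Model (P),
\[ J(s)-J(1-s)=2\sqrt{\lambda_0\lambda_1}\,\big[2x\sinh(B/2)-\sinh(Bx)\big], \]
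which is non-negative because $\sinh$ is convex on $\R_+$. In Model (D) with two outputs, the two values of $\log(W_1/W_0)$ have opposite signs. Hence
\[ e^{-J(s)}-e^{-J(1-s)}=A\sinh(bx)-A'\sinh(b'x) \]
for some $A,A',b,b'>0$. This expression vanishes at $x=\frac12$, and $\sinh(bx)/\sinh(b'x)$ is monotone on $(0,\infty)$. So it does not change sign on $[0,\frac12]$. Exchanging the inputs reverses this sign.
\end{proof}

\begin{lemma}
\label{lem:kstar}
Under Assumption~\ref{ass:skew}, we have $k_*\ge3$ and $1/k_*\le s_-<s_+\le2/k_*$.
\end{lemma}
\begin{proof}
The assumption gives $s_-<s_*\le\frac12$, so $k_*\ge3$. By definition, $1/k_*\le s_-<1/(k_*-1)$. If $2/k_*<s_+$, then both $1/(k_*-1)$ and $2/k_*$ lie in $(s_-,s_+)$. The term $k=k_*-1$ of \eqref{eq:Estar} then exceeds $E_*$, which is impossible.
\end{proof}

\section{Upper bound on the value function}
\label{sec:upper}

In this section we prove the following estimates, which do not require Assumption~\ref{ass:skew}.

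\begin{proposition}
\label{prop:upper}
Consider either model, and let $\eta>0$.
\begin{enumerate}
\item Let $\rho\ge0$, let $k\ge2$ be an integer, and set $E:=\min\{E_0(\rho),J(1/k),J(2/(k+1))\}$. There is a constant $C$ such that, for all $T\ge0$ and $M\ge2$,
\[ v(T,M)\le CM^\rho e^{-(E-\eta)T}. \]
\item Let $M\ge2$ and $0<\theta\le1/M$. There is a constant $C$ such that $v(T,M)\le Ce^{-(J(\theta)-\eta)T}$ for all $T\ge0$.
\end{enumerate}
\end{proposition}

We first work in Model (D). For the first point, we set $r:=1+\rho$ and $\theta:=1/k$. For the second point, we set $r:=1$ and $E:=J(\theta)$. In both cases $\delta\in(0,\theta)$ is a small parameter and $\epsilon:=\delta^2$.

\subsection{The potential}

Define
\[ \psi(t):=\begin{cases}\epsilon e^t&\text{if }t\le0,\\ \epsilon(1+t+t^2/2)&\text{if }t>0,\end{cases}\qquad\quad\bar\psi(t):=\int_{-\infty}^t\min\{\psi'(u),\theta\}\,\d u. \]
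Let $\chi$ be either of these functions. Then $\chi'$ is Lipschitz, and $0\le\chi''\le\min\{\epsilon,\chi'\}$ almost everywhere. In particular $e^{-t}\chi'(t)$ is non-increasing. By integration, for all $t,h\in\R$,
\begin{align}
\chi(t+h)&\le\chi(t)+\chi'(t)h+\epsilon h^2/2,\label{eq:heavy}\\
\chi(t+h)&\le\chi(t)+\chi'(t)(e^h-1).\label{eq:light}
\end{align}
For $y\in\R^M$, the potential is
\begin{equation}
\label{eq:U}
U(y):=\min_{j\le M}\ \min_{c\in\R}\Big[c+\bar\psi(y_j-c)+\sum_{i\ne j}\psi(y_i-c)\Big].
\end{equation}
The inner minimum has the form of an optimized certainty equivalent \cite{BT}. It is attained, because $M\ge2$ and $\psi$ grows quadratically. Since $\psi-\bar\psi$ is non-decreasing, the outer minimum is attained at an index $j$ for which $y_j$ is largest. For each $y$ we fix such a minimizer $(j,c)$, and we define the \emph{shares}
\[ a_j:=\bar\psi'(y_j-c),\qquad a_i:=\psi'(y_i-c)\quad(i\ne j). \]
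They are positive, and the first-order condition in $c$ gives $\sum_ia_i=1$. We write $a(S):=\sum_{i\in S}a_i$.

\begin{lemma}
\label{lem:U}
With $C_\epsilon:=\epsilon^{-1}e^{1/\epsilon}$, the following hold:
\begin{enumerate}
\item $U(0)\le\log M+\epsilon$.
\item $\sum_{i\ne j}e^{y_i}\le C_\epsilon e^{U(y)}$.
\item Either $a_j=\theta$, or $a_i<\theta$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first point, take $c=\log M$ in \eqref{eq:U}. For the second, note that $\psi'(t)\le1$ implies $t\le1/\epsilon$, and hence $e^t\le C_\epsilon\psi'(t)$. Thus $\sum_{i\ne j}e^{y_i-c}\le C_\epsilon$, and we conclude because $c\le U(y)$. For the third, if $a_j<\theta$ then $a_j=\psi'(y_j-c)$, and this is the largest share since $y_j$ is the largest coordinate.
\end{proof}

\subsection{One step of the dynamics}

We apply the potential to $y_i=r^{-1}\log L^i_t$. If the inputs $x\in\{0,1\}^M$ are used at time $t+1$, then $y$ becomes $y+\xi$, where $\xi_i:=r^{-1}\log w_{x_i}(Z)$ and $Z$ is uniform under $\Q$. We call message $i$ \emph{heavy} if $a_i>\delta$, and \emph{light} otherwise. Let $H$ be the set of heavy messages, and let $D:=1-a(H)$ be the total share of the light ones.

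\begin{lemma}
\label{lem:step}
Let $y\in\R^M$, $x\in\{0,1\}^M$ and $s:=a(\{i:x_i=0\})$. Then
\[ \E_\Q\,e^{r[U(y+\xi)-U(y)]}\le e^{\delta B^2/2-\Gamma_{1/r}(s)}. \]
If all light messages have the same input, the inequality holds with $J(s)$ in place of $\Gamma_{1/r}(s)$.
\end{lemma}
\begin{proof}
If $D>0$, define $\kappa$ by $De^\kappa=\sum_{i\notin H}a_ie^{\xi_i}$. Otherwise set $\kappa:=\xi_1$. In both cases $|\xi_i-\kappa|\le B/r$ for all $i$. We bound $U(y+\xi)$ by using the pair $(j,c+\kappa)$ in \eqref{eq:U}. The argument of the $i$-th term then moves by $\xi_i-\kappa$.

By \eqref{eq:light}, the light terms increase in total by at most $\sum_{i\notin H}a_i(e^{\xi_i-\kappa}-1)=0$. There are at most $1/\delta$ heavy terms, and we apply \eqref{eq:heavy} to each. Since $\epsilon=\delta^2$, we obtain
\[ U(y+\xi)-U(y)\le\kappa+\sum_{i\in H}a_i(\xi_i-\kappa)+\frac{\delta B^2}{2r^2}=\zeta+\frac{\delta B^2}{2r^2},\qquad\zeta:=D\kappa+\sum_{i\in H}a_i\xi_i. \]
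By convexity of the exponential, $e^\zeta\le\sum_{i\le M}a_ie^{\xi_i}=s\,w_0(Z)^{1/r}+(1-s)\,w_1(Z)^{1/r}$. Hence $\E_\Q e^{r\zeta}\le e^{-\Gamma_{1/r}(s)}$. If all light messages have the same input, then $\zeta=\sum_{i\le M}a_i\xi_i$, and $\E_\Q e^{r\zeta}=e^{-J(s)}$. Both claims follow, as $r\ge1$.
\end{proof}

\subsection{Choice of the control}

The next lemma explains the form of \eqref{eq:Estar}.

\begin{lemma}
\label{lem:subset}
If $\theta=1/k$, there is a set $S$ of messages such that $1/k\le a(S)\le2/(k+1)$.
\end{lemma}
\begin{proof}
If $a_j=\theta$, take $S=\{j\}$. Otherwise all shares are less than $1/k$, by Lemma~\ref{lem:U}. Start from the partition into singletons, and merge two blocks as long as some pair has total share less than $1/k$. At the end, every block has share less than $1/k$, so there are at least $k+1$ blocks. Let $S$ be the union of the two blocks with the smallest shares. Then $a(S)\le2/(k+1)$, and $a(S)\ge1/k$ because these blocks were not merged.
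\end{proof}

\begin{lemma}
\label{lem:control}
If $\delta$ is small enough, then for every $y\in\R^M$ there is $x\in\{0,1\}^M$ such that
\[ \E_\Q\,e^{r[U(y+\xi)-U(y)]}\le e^{-(E-\eta)}. \]
In the setting of the first point of Proposition~\ref{prop:upper}, the choice of $\delta$ does not depend on $M$.
\end{lemma}
\begin{proof}
We start with the setting of the second point. Since $\theta\le1/M$, the shares cannot all be less than $\theta$. So $a_j=\theta$, and $j$ is heavy. Give input $0$ to $j$ and input $1$ to all other messages. Lemma~\ref{lem:step} yields the bound $e^{\delta B^2/2-J(\theta)}$.

We turn to the setting of the first point. Let $q$ be a maximizer of $\Gamma_{1/r}$, and let $S$ be given by Lemma~\ref{lem:subset}. By concavity, $I:=\{s:J(s)\ge E\}$ is an interval. It contains $1/k$ and $2/(k+1)$, hence $a(S)$. It also contains $q$, since $J(q)\ge\Gamma_{1/r}(q)=E_0(\rho)$. Give input $0$ to the messages of $H\cap S$ and input $1$ to those of $H\setminus S$. With $s_0:=a(H\cap S)$, we have
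\[ s_0\le a(S)\le s_0+D. \]

\textbf{Case 1: $q\le s_0$.} Give input $1$ to all light messages. Then $s=s_0$ lies between $q$ and $a(S)$, so $J(s)\ge E$.

\textbf{Case 2: $q\ge s_0+D$.} Give input $0$ to all light messages. Then $s=s_0+D$ lies between $a(S)$ and $q$, so $J(s)\ge E$.

\textbf{Case 3: $s_0<q<s_0+D$.} Switch the light messages from input $1$ to input $0$ one at a time. Then $s$ moves from $s_0$ to $s_0+D$ by steps of size at most $\delta$, and we stop when $|s-q|\le\delta$. This gives $\Gamma_{1/r}(s)\ge E-\omega(\delta)$, where $\omega$ is the modulus of continuity of $\Gamma_{1/r}$.

In each case, Lemma~\ref{lem:step} gives the result as soon as $\delta B^2/2+\omega(\delta)\le\eta$.
\end{proof}

\begin{remark}
When only the leader receives input $0$, the control tests it against all other messages. This step is reminiscent of the confirmation phase of Yamamoto and Itoh \cite{YI}.
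\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
In Model (D), we use at each time the inputs of Lemma~\ref{lem:control} for $y_t=r^{-1}\log L_t$. Since $r\ge1$, the second point of Lemma~\ref{lem:U} gives
\[ \cR(L_T)=\sum_{i\ne j}L_T^i\le\Big(\sum_{i\ne j}(L^i_T)^{1/r}\Big)^r\le C_\epsilon^r\,e^{rU(y_T)}. \]
By successive conditioning, $\E_\Q e^{rU(y_T)}\le e^{rU(0)}e^{-(E-\eta)T}\le e^{r\epsilon}M^re^{-(E-\eta)T}$. Dividing by $M$ and using Lemma~\ref{lem:value}, we obtain both points.

In Model (P), divide time into slots of length $\Delta$. On each slot, use the constant intensity $\lambda_0$ or $\lambda_1$, and record only whether a count occurs. This gives $\lfloor T/\Delta\rfloor$ steps of Model (D), with $W_x=(e^{-\Delta\lambda_x},1-e^{-\Delta\lambda_x})$. Let $\Gamma^\Delta_\alpha$ be the corresponding function. Uniformly in $\alpha,s\in[0,1]$, we have
\begin{align*}
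m_\alpha^{(s,1-s)}\big(e^{-\Delta\lambda_0},e^{-\Delta\lambda_1}\big)&=1-\Delta\big(s\lambda_0+(1-s)\lambda_1\big)+O(\Delta^2),\\
m_\alpha^{(s,1-s)}\big(1-e^{-\Delta\lambda_0},1-e^{-\Delta\lambda_1}\big)&=\Delta\,m_\alpha^{(s,1-s)}(\lambda_0,\lambda_1)+O(\Delta^2).
\end{align*}
The first line holds for $\alpha=0$ and $\alpha=1$, hence in between. The second follows from homogeneity and monotonicity of the means. Thus $\Gamma^\Delta_\alpha/\Delta\to\Gamma_\alpha$ uniformly as $\Delta\to0$. We choose $\Delta$ such that the uniform distance is at most $\eta/2$, and apply the discrete result with $\Delta\eta/2$ in place of $\eta$.
\end{proof}

\section{Lower bound on the value function}
\label{sec:lower}

Assumption~\ref{ass:skew} is in force throughout this section. We establish the two propositions below, and then deduce Theorem~\ref{thm:main}.

\begin{proposition}
\label{prop:finite}
Let $k\ge2$, and let $\theta$ satisfy either $\theta=s_*$ or $1/k\le\theta\le s_*$. Assume that $J(n/k)\le J(\theta)$ for $n=0,\dots,k$. For every $\eta>0$, there is $c>0$ such that
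\[ \forall T\ge0,\qquad v(T,k)\ge c\,e^{-(J(\theta)+\eta)T}. \]
\end{proposition}

By Lemma~\ref{lem:kstar}, this applies to $k=k_*$ and $\theta=s_-$, for which $J(\theta)=E_*$.

\begin{proposition}
\label{prop:rate}
If $M_T\ge k_*$ and $T^{-1}\log M_T\to R$, then $\limsup_{T\to\infty}-T^{-1}\log v(T,M_T)\le F(R)$.
\end{proposition}

\subsection{Submartingale property}

Both proofs use power means of the likelihoods. Fix a control, $\alpha\le1$, and constants $c_i>0$ and $\nu_i\in\R$. Let $X^i_t:=c_ie^{\nu_it}L^i_t$, and let $Y_t$ be the power mean of order $\alpha$ of $(X^i_t)_{i\le M}$ with uniform weights. For a probability vector $a$ and $x\in\{0,1\}^M$, set
\[ K_\alpha(a,x):=\begin{cases}
\sum_ia_i(\lambda_{x_i}-\nu_i)-m^a_\alpha\big((\lambda_{x_i})_i\big)&\text{in Model (P)},\\[3pt]
-\log\sum_zm^a_\alpha\big((e^{\nu_i}W_{x_i}(z))_i\big)&\text{in Model (D)}.
\end{cases} \]
With $s=a(\{i:x_i=0\})$, we have in both models
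\begin{equation}
\label{eq:K}
K_0(a,x)=J(s)-\sum_ia_i\nu_i,\qquad K_\alpha(a,x)=\Gamma_\alpha(s)\ \text{ if all }\nu_i=0\text{ and }\alpha\in[0,1].
\end{equation}

\begin{lemma}
\label{lem:sub}
Let $K$ be such that $K_\alpha(a,x)\le K$ for all $a$ and $x$. Then $e^{Kt}Y_t$ is a $\Q$-submartingale. If $\alpha=0$, it is enough to assume the inequality for the uniform vector $a$.
\end{lemma}
\begin{proof}
Let $a^i_t:=(X^i_t)^\alpha/\sum_j(X^j_t)^\alpha$, which is uniform when $\alpha=0$. Multiplying each $X^i_t$ by a factor $f_i>0$ multiplies $Y_t$ by $m^{a_t}_\alpha(f)$. In Model (D), this gives
\[ \E_\Q[Y_{t+1}\mid\cF_t]=e^{-K_\alpha(a_t,\gamma_{t+1})}\,Y_t\ge e^{-K}Y_t. \]
In Model (P), $X^i$ has logarithmic derivative $\nu_i+1-\gamma^i_t$ between counts, and is multiplied by $\gamma^i_t$ at a count. Therefore
\[ \frac{\d Y_t}{Y_{t-}}=-\Big[\sum_ia^i_{t-}(\gamma^i_t-\nu_i)-m^{a_{t-}}_\alpha(\gamma_t)\Big]\d t+\big(m^{a_{t-}}_\alpha(\gamma_t)-1\big)(\d N_t-\d t). \]
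The bracket is a convex function of $\gamma_t\in[\lambda_0,\lambda_1]^M$. It is thus largest at a vertex of this cube, where it is at most $K$. So $e^{Kt}Y_t$ has a non-negative drift. On $[0,T]$ we have $Y_t\le C^{1+N_T}$ for some constant $C$, and hence the compensated integral is a true martingale.
\end{proof}

\subsection{Finitely many messages}

We now prove Proposition~\ref{prop:finite}. We follow the geometric mean of the $k$ likelihoods until the gap between the two largest reaches a multiple of the remaining time. From then on, we follow only these two. Fix a control with $k$ messages, and let $\nu:=J'(\theta)\ge0$. Since $J'(s_*)=0$, the hypothesis on $\theta$ gives
\begin{equation}
\label{eq:nu}
\nu/k\le\nu\theta.
\end{equation}

\textbf{1.} Let $s\in[0,1]$ and $s':=\min\{s,1-s\}$. By Assumption~\ref{ass:skew} and concavity,
\begin{equation}
\label{eq:tangent}
\max\{J(s),J(1-s),0\}=J(s')\le J(\theta)+\nu(s'-\theta)\le J(\theta)+\nu(s-\theta).
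\end{equation}
For $i\ne j$, consider the pair $X_t=(e^{-\nu(T-t)}L^i_t,\,L^j_t)$. By \eqref{eq:K} and \eqref{eq:tangent}, it satisfies $K_0(a,x)\le J(\theta)-\nu\theta$ for all $a$ and $x$. By uniform continuity, there is $\beta>0$, independent of $T$ and of the control, such that $K_{-\beta}(a,x)\le J(\theta)-\nu\theta+\eta$ for all $a$ and $x$.

The power mean of order $-\beta$ of two numbers lies between their minimum and $2^{1/\beta}$ times their minimum. Let $\sigma\le T$ be a stopping time of the completed filtration. Lemma~\ref{lem:sub} and optional sampling show that, on the event $\{L^i_\sigma\ge e^{\nu(T-\sigma)}L^j_\sigma\}$,
\begin{equation}
\label{eq:pair}
\E_\Q\big[\min\{L^i_T,L^j_T\}\mid\cF_\sigma\big]\ge2^{-1/\beta}\,e^{-(J(\theta)-\nu\theta+\eta)(T-\sigma)}\,L^j_\sigma.
\end{equation}

\textbf{2.} Let $G_t:=\log(L^{(1)}_t/L^{(2)}_t)$, and choose
\[ \sigma:=\inf\{t\ge0:G_t\ge\nu(T-t)\}. \]
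We have $\sigma\le T$ because $G_T\ge0$. The process $G$ starts from $0$. In Model (P) it is right-continuous with jumps of size at most $B$, and in Model (D) its steps have size at most $B$. In both models,
\[ \nu(T-\sigma)\le G_\sigma\le\nu(T-\sigma)+\nu+B. \]
By the left inequality, \eqref{eq:pair} applies to the two leading messages at time $\sigma$. Moreover, $\cR(L_T)\ge\min\{L^i_T,L^j_T\}$ for every pair $i\ne j$. Hence
\begin{equation}
\label{eq:stopped}
\E_\Q\,\cR(L_T)\ge2^{-1/\beta}e^{-(J(\theta)+\eta)T}\;\E_\Q\Big[e^{J(\theta)\sigma}\,e^{\nu\theta(T-\sigma)}L^{(2)}_\sigma\Big].
\end{equation}

\textbf{3.} Let $\Pi_t:=\prod_{i\le k}(L^i_t)^{1/k}$. By the upper bound on $G_\sigma$ and \eqref{eq:nu},
\[ \Pi_\sigma\le e^{G_\sigma/k}L^{(2)}_\sigma\le e^{\nu+B}\,e^{\nu\theta(T-\sigma)}L^{(2)}_\sigma. \]
Since $J(n/k)\le J(\theta)$ for all $n$, Lemma~\ref{lem:sub} with $\alpha=0$ shows that $e^{J(\theta)t}\Pi_t$ is a submartingale. It starts from $1$, so the expectation on the right of \eqref{eq:stopped} is at least $e^{-\nu-B}$. With Lemma~\ref{lem:value}, this proves Proposition~\ref{prop:finite}. \qed

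\subsection{A dynamic programming inequality}

The next lemma bounds the value function by its value for a shorter horizon and fewer messages. It is a variant of the product inequality of Shannon, Gallager and Berlekamp \cite{SGB}. Its use on short blocks, with an order that varies from block to block, follows an idea of Augustin \cite{Augustin,Nakiboglu}.

\begin{lemma}
\label{lem:dpp}
There is a constant $A>0$ with the following property. For all $\rho\in[0,\rho_*]$, $M\ge2$, and all times $1\le\ell\le T$, there is an integer $M'\in[Me^{-A\ell},M]$ such that
\[ v(T,M)\ge\frac{e^{-\ell E_0(\rho)}}{(2+2\log M)^{1+\rho}}\Big(\frac M{M'}\Big)^\rho\,v(T-\ell,M'). \]
\end{lemma}
\begin{proof}
Fix a control and set $r:=1+\rho$.

\textbf{1.} Under $\Q$, the observations after time $\ell$ are independent of $\cF_\ell$ and, once shifted, have law $\Q$. If we freeze the path up to time $\ell$, the ratios $L^i_T/L^i_\ell$ are therefore the likelihoods of a control with horizon $T-\ell$. Given $j\le M$, replace the $j$ largest values of $L^i_\ell$ by $L^{(j)}_\ell$, and the others by $0$. Monotonicity and homogeneity of $\cR$, together with Lemma~\ref{lem:value}, give
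\begin{equation}
\label{eq:cond}
\E_\Q[\cR(L_T)\mid\cF_\ell]\ge\max_{j\le M}\ j\,L^{(j)}_\ell\,v(T-\ell,j).
\end{equation}

\textbf{2.} There is $b>0$, depending only on the channel, such that $\E_\Q(L^i_\ell)^2\le e^{b\ell}$. In Model (D), this follows from $L^i_\ell\le|\cZ|^\ell$. In Model (P), $(L^i_\ell)^2$ is the likelihood of the intensity $(\gamma^i)^2$, multiplied by $\exp\int_0^\ell(\gamma^i_u-1)^2\d u$. We set
\[ A:=b+2E_*+2(1+\rho_*)\log2,\qquad j_0:=Me^{-A\ell}. \]
Write $\sum_j(L^{(j)}_\ell)^{1/r}=\Sigma_1+\Sigma_2$, where $\Sigma_1$ collects the indices $j<j_0$. By Lemma~\ref{lem:sub} with $\alpha=1/r$,
\[ \E_\Q(\Sigma_1+\Sigma_2)^r\ge M^re^{-\ell E_0(\rho)}. \]
By H\"older's inequality, $\Sigma_1^r\le j_0^{\,r-1/2}\big(\sum_i(L^i_\ell)^2\big)^{1/2}$. Since $r\ge1$, $\ell\ge1$ and $E_0(\rho)\le E_*$, we get
\[ \E_\Q\Sigma_1^r\le M^re^{-(A-b)\ell/2}\le2^{-r}M^re^{-\ell E_0(\rho)}. \]
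Minkowski's inequality now gives $\E_\Q\Sigma_2^r\ge2^{-r}M^re^{-\ell E_0(\rho)}$.

\textbf{3.} Since $\sum_{j\le M}1/j\le1+\log M$, we have $\Sigma_2^r\le(1+\log M)^r\max_{j\ge j_0}j^rL^{(j)}_\ell$. Let $M'$ minimize $j^{-\rho}v(T-\ell,j)$ over the integers $j\in[j_0,M]$. This choice does not depend on the control. By \eqref{eq:cond},
\[ \E_\Q\,\cR(L_T)\ge\frac{v(T-\ell,M')}{(M')^\rho}\;\E_\Q\max_{j\ge j_0}j^rL^{(j)}_\ell\ge\frac{v(T-\ell,M')}{(M')^\rho}\cdot\frac{M^re^{-\ell E_0(\rho)}}{(2+2\log M)^r}. \]
It remains to divide by $M$ and take the infimum over the controls.
\end{proof}

\subsection{Positive rates}

We now prove Proposition~\ref{prop:rate}. We iterate Lemma~\ref{lem:dpp}, and we raise $\rho$ when the number of messages has fallen faster than at rate $R$. Let $\ell:=\lceil T^{1/4}\rceil$, and define $g:\R\to\R_+$ by
\[ g(0)=0,\qquad g'(x)=\rho_*\min\big\{1,\,x^+/\sqrt T\big\}. \]
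For all $x,h\in\R$, we have
\begin{equation}
\label{eq:g}
g(x)\ge\rho_*(x-\sqrt T),\qquad g(x+h)\le g(x)+g'(x)h+\frac{\rho_*h^2}{2\sqrt T}.
\end{equation}
Set $M^{0}:=M_T$ and $T_n:=T-n\ell$. Given the integer $M^n$, where $n$ is an index, let
\[ x_n:=\log(M^0/M^n)-n\ell R,\qquad\rho_n:=g'(x_n)\in[0,\rho_*]. \]
As long as $T_n\ge\ell$ and $M^n\ge k_*e^{A\ell}$, let $M^{n+1}$ be the integer given by Lemma~\ref{lem:dpp} for $(T_n,M^n,\rho_n)$. Let $\bar n\le T/\ell$ be the first index at which one of these two conditions fails. By construction, $M^{\bar n}\ge k_*$.

For $n<\bar n$, the increment $h_n:=x_{n+1}-x_n=\log(M^n/M^{n+1})-\ell R$ satisfies $|h_n|\le(A+R)\ell$. In particular $h_n^2/\sqrt T$ is bounded. Lemma~\ref{lem:dpp}, the definition of $F$ and \eqref{eq:g} give, uniformly in $n$,
\begin{align*}
\log\frac{v(T_{n+1},M^{n+1})}{v(T_n,M^n)}&\le\ell\,[E_0(\rho_n)-\rho_nR]-\rho_nh_n+O(\log T)\\
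&\le\ell F(R)+g(x_n)-g(x_{n+1})+O(\log T).
\end{align*}
We sum over $n<\bar n$, noting that $\bar n\log T=o(T)$. We bound $v(T_{\bar n},M^{\bar n})$ from below by Lemma~\ref{lem:value} and by Proposition~\ref{prop:finite} with $k=k_*$. For every $\eta>0$, this yields
\begin{equation}
\label{eq:sum}
-\log v(T,M_T)\le(T-T_{\bar n})F(R)-g(x_{\bar n})+T_{\bar n}E_*+\eta T+o(T).
\end{equation}

We claim that $g(x_{\bar n})\ge\rho_*RT_{\bar n}-o(T)$. If $T_{\bar n}<\ell$, this holds because $g\ge0$. Otherwise $M^{\bar n}<k_*e^{A\ell}$, so $x_{\bar n}\ge RT_{\bar n}-o(T)$, and the claim follows from \eqref{eq:g}.

Finally, $E_*-\rho_*R=E_0(\rho_*)-\rho_*R\le F(R)$. The right-hand side of \eqref{eq:sum} is thus at most $TF(R)+\eta T+o(T)$. Since $\eta$ is arbitrary, Proposition~\ref{prop:rate} is proved. \qed

\subsection{Proof of the main result}

For the first point of Theorem~\ref{thm:main}, apply the first point of Proposition~\ref{prop:upper} with $\rho\le\rho_*$ and an integer $k$ attaining the maximum in \eqref{eq:Estar}. Then $E=E_0(\rho)$. Optimizing over $\rho$, we get
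\[ \liminf_{T\to\infty}-\frac1T\log v(T,M_T)\ge F(R). \]
Proposition~\ref{prop:rate} gives the reverse inequality.

For the second point, the case $M\ge k_*$ is the first point with $R=0$. Let $M<k_*$ and $\theta:=\min\{s_*,1/M\}$. The exponent $J(\theta)$ is achieved by the second point of Proposition~\ref{prop:upper}. The converse follows from Proposition~\ref{prop:finite} with $k=M$, once we check that $J(n/M)\le J(\theta)$ for all $n$. This is clear if $\theta=s_*$. Otherwise $\theta=1/M\in(s_-,s_*)$, so $J(\theta)>E_*$. For $n\ge2$, Lemma~\ref{lem:kstar} gives $n/M\ge2/k_*\ge s_+$, so $J(n/M)\le E_*$. The cases $n=0$ and $n=1$ are immediate. \qed

\section{Examples}
\label{sec:examples}

\subsection{The Poisson channel}

In Model (P), we have $\Gamma_{1/2}(s)=s(1-s)(\sqrt{\lambda_1}-\sqrt{\lambda_0})^2$. The zero-rate exponent without feedback is therefore $E_0(1)=\frac14(\sqrt{\lambda_1}-\sqrt{\lambda_0})^2=\frac12J(\frac12)$. By concavity, $J(\frac13)\ge\frac23J(\frac12)$, and the term $k=3$ of \eqref{eq:Estar} gives $E_*\ge\frac43E_0(1)$. Hence $\rho_*>1$: feedback strictly improves the exponent at low rates, whatever the dark current.

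The table below takes $\lambda_1=1$ and compares three exponents at rate zero.
\begin{center}
\begin{tabular}{ccccc}
\hline
$\lambda_0$&without feedback&with feedback, $E_*$&sphere packing, $J(s_*)$&$k_*$\\
\hline
$0.5$&$0.0214$&$J(1/3)\approx0.0396$&$0.0430$&$3$\\
$0.1$&$0.1169$&$J(1/2)\approx0.2338$&$0.2420$&$4$\\
$0.01$&$0.2025$&$J(1/4)\approx0.4363$&$0.4546$&$4$\\
$0.001$&$0.2344$&$J(1/5)\approx0.5490$&$0.5757$&$5$\\
\hline
\end{tabular}
\end{center}
For $\lambda_0=0.1$, feedback exactly doubles the exponent. As $\lambda_0\to0$, we have $J(s)\to(1-s)\lambda_1$ for every $s>0$. It follows that $k_*\to\infty$, and that $E_*$ and $J(s_*)$ both tend to $\lambda_1$. So the gap to the sphere-packing exponent is positive for every positive dark current, and closes in the ideal limit considered in \cite{Lapidoth}.

\subsection{An asymmetric binary channel}

In Model (D), take $W_0=(0.999,\,0.001)$ and $W_1=(0.5,\,0.5)$. This describes a detector that rarely fires in the dark and misses half of the pulses. Here
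\[ J(s)=-\log\frac{1.998^s+0.002^s}2,\qquad s_*\approx0.318. \]
Since $J(\frac13)>J(\frac23)$, Lemma~\ref{lem:skew} shows that Assumption~\ref{ass:skew} holds with this labelling of the inputs. The maximum in \eqref{eq:Estar} is attained at $k=4$, and $k_*=5$.

By Theorem~\ref{thm:main}, the exponent is $J(s_*)\approx0.3676$ for two or three messages, $J(1/4)\approx0.3564$ for four messages, and $E_*=J(2/5)\approx0.3551$ for any larger fixed number. On this channel the third message costs nothing in the exponent, while the fourth and the fifth each lower it.

\begin{thebibliography}{99}

\bibitem{Augustin} U.~Augustin. \emph{Noisy Channels}. Habilitation thesis, Universit\"at Erlangen-N\"urnberg, 1978.

\bibitem{BC} N.~Baradel and Q.~Cormier. Optimal control under unknown intensity with Bayesian learning. arXiv:2411.04917, 2024.

\bibitem{BT} A.~Ben-Tal and M.~Teboulle. An old-new concept of convex risk measures: the optimized certainty equivalent. \emph{Math. Finance}, 17(3), 2007.

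\bibitem{Berlekamp} E.~R. Berlekamp. \emph{Block Coding with Noiseless Feedback}. PhD thesis, MIT, 1964.

\bibitem{Bremaud} P.~Br\'emaud. \emph{Point Processes and Queues: Martingale Dynamics}. Springer, 1981.

\bibitem{Burnashev} M.~V. Burnashev. On the reliability function of a binary symmetric channel with feedback. \emph{Probl. Inf. Transm.}, 24(1), 1988.

\bibitem{Dyachkov} A.~G. D'yachkov. Upper bounds on the error probability for discrete memoryless channels with feedback. \emph{Probl. Inf. Transm.}, 11(4), 1975.

\bibitem{Gallager} R.~G. Gallager. A simple derivation of the coding theorem and some applications. \emph{IEEE Trans. Inform. Theory}, 11(1), 1965.

\bibitem{Horstein} M.~Horstein. Sequential transmission using noiseless feedback. \emph{IEEE Trans. Inform. Theory}, 9(3), 1963.

\bibitem{Kabanov} Yu.~M. Kabanov. The capacity of a channel of the Poisson type. \emph{Theory Probab. Appl.}, 23(1), 1978.

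\bibitem{Lapidoth} A.~Lapidoth. On the reliability function of the ideal Poisson channel with noiseless feedback. \emph{IEEE Trans. Inform. Theory}, 39(2), 1993.

\bibitem{Nakiboglu} B.~Nakibo\u{g}lu. The sphere packing bound for DSPCs with feedback \`a la Augustin. arXiv:1806.11531, 2018.

\bibitem{NZ} B.~Nakibo\u{g}lu and L.~Zheng. Errors-and-erasures decoding for block codes with feedback. arXiv:0903.4386, 2009.

\bibitem{SGB} C.~E. Shannon, R.~G. Gallager, and E.~R. Berlekamp. Lower bounds to error probability for coding on discrete memoryless channels, I and II. \emph{Inform. Control}, 10, 1967.

\bibitem{Wyner} A.~D. Wyner. Capacity and error exponent for the direct detection photon channel, Parts I and II. \emph{IEEE Trans. Inform. Theory}, 34(6), 1988.

\bibitem{YI} H.~Yamamoto and K.~Itoh. Asymptotic performance of a modified Schalkwijk--Barron scheme for channels with noiseless feedback. \emph{IEEE Trans. Inform. Theory}, 25(6), 1979.

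\bibitem{Zigangirov} K.~Sh. Zigangirov. Upper bounds for the error probability for channels with feedback. \emph{Probl. Inf. Transm.}, 6(2), 1970.

\end{thebibliography}

\end{document}
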